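\documentclass[pre,aps,onecolumn,amsmath,amssymb]{revtex4}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\begin{document}

\title{Radiative decay and exact limit statistics of solitons in massive multichannel optical fiber communication systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a nonlinear Schr\"odinger soliton under the white-noise gain and loss produced by Raman cross talk with random bit patterns. Earlier simulations supported the adiabatic theory of this problem, which neglects radiation. We determine the weak-noise limit rigorously, with radiation included, up to any fixed multiple of the distance over which the amplitude changes by a factor of order one. In this limit the adiabatic theory is not exact. The amplitude converges to $\exp[2B(\tau)-\tau]$ instead of $\exp[2B(\tau)]$, where $B$ is the accumulated gain and $\tau$ is its variance. We also obtain the limits of the frequency and position when smooth self and cross frequency shift terms are present. The mutual distribution of amplitude $\eta$, frequency and position is the adiabatic one multiplied by $\eta^{-1/4}e^{-\tau/8}$. The proof does not require the radiated energy to be small.
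\end{abstract}

\maketitle

\section{Introduction}

A soliton in a random medium changes in two ways: its parameters fluctuate, and it emits radiation. Most statistical theories of solitons keep the first effect and assume that the second is harmless. Multichannel optical fiber systems provide a sharp test of this assumption. There, delayed Raman response transfers energy in every collision between pulses from different channels. Since the bit patterns are random, a given pulse experiences a random gain. Adiabatic perturbation theory then predicts a lognormal amplitude, intermittent frequency shifts, and a large bit-error-rate (BER) \cite{CP2005,P2007}.

Chung and Peleg \cite{CP2008} derived a stochastic nonlinear Schr\"odinger (NLS) equation for this system that retains the radiation. Their Monte Carlo simulations agreed well with the adiabatic theory for the frequency moments, the BER, and the mutual probability density function (PDF) of amplitude and position. However, the variance $\tau$ of the accumulated gain was at most about $0.006$ in these simulations. They therefore leave open whether the adiabatic statistics is exact for weak noise, and what happens at $\tau$ of order one, where intermittency is fully developed.

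In this paper we answer both questions by a limit theorem, valid for every finite $\tau$. Radiation multiplies the adiabatic amplitude by the nonrandom factor $e^{-\tau}$. Under cross talk alone the soliton keeps the fraction $e^{-\tau}$ of the energy of the field, so the theorem covers states in which almost all of the energy is radiation. We now summarize the related research.

Later work on Raman cross talk related the adiabatic amplitude to random cascade models \cite{P2009} and examined radiation in deterministic multichannel transmission \cite{Later}. Garnier combined inverse scattering with a diffusion approximation to derive effective laws that include radiative loss. He treated NLS solitons in random media \cite{G1998} and Korteweg--de Vries (KdV) solitons under several kinds of noise, including a uniform random gain \cite{G2001}. These derivations rest on an adiabatic hypothesis about the emitted radiation.

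The closest rigorous results known to us concern KdV with multiplicative noise of strength $\sigma$. De Bouard and Debussche \cite{dBD} and Westdorp and Hupkes \cite{WH} control the soliton for times small compared with $\sigma^{-2}$. The latter authors note that arbitrary multiples of $\sigma^{-2}$ are beyond their method, because the radiated energy is no longer small. Holmer and Zhang \cite{HZ} measure the amplitude by the eigenvalue of the Lax operator, as we do, and resolve its It\^o drift. Their estimates hold until the solution leaves a small neighborhood of a soliton, and they exclude such an exit for times $o(\sigma^{-2})$.

To pass this scale we need two new ingredients. The first is a bound, uniform in the initial data, on the time for which a solution without large solitons can remain concentrated. The second is a proof that the noise does not build new solitons out of the radiation. We borrow several tools: soliton removal by the Darboux transformation \cite{MP,KT}, the perturbation determinant and conservation laws depending on the spectral parameter \cite{KVZ,HKV}, interaction Morawetz functionals \cite{PV}, and the Krylov--Bogolyubov construction of invariant measures.

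Section II A presents the model. Section II B states the theorem and derives the statistics of the soliton parameters. The proof is given in Sec.~III, and Sec.~IV contains our conclusions.

\section{The stochastic model and its weak-noise limit}

\subsection{Formulation of the model}

The model of Ref.~\cite{CP2008} is
\begin{equation}
i\psi_z+\psi_{tt}+2|\psi|^2\psi=i\epsilon_R\xi(z)\psi-\epsilon_R\psi\,\partial_t|\psi|^2-c_1\psi_t+ic_1\beta\psi .
\label{cp}
\end{equation}
Here $\beta$ is the soliton frequency and $\xi$ is Gaussian white noise, with $\langle\xi(z)\xi(z')\rangle=D_N\delta(z-z')$. The noise is understood in the Stratonovich sense, as in the calculations of Ref.~\cite{CP2008}. We set
\[
\sigma^2=\epsilon_R^2D_N,\qquad \tau=\sigma^2z,\qquad B(\tau)=\epsilon_R\int_0^z\xi\,dz' .
\]
Then $B$ is a standard Brownian motion. We use the same $B$ for all $\sigma$.

The derivative terms in Eq.~(\ref{cp}) are narrow-band approximations. Taken literally, $-c_1\psi_t$ multiplies the Fourier modes by the unbounded factor $e^{-c_1\omega z}$. We therefore use a response function $h$ for the self frequency shift and a bounded gain curve $g$ for the cross frequency shift:
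\begin{equation}
i\psi_z+\psi_{tt}+2|\psi|^2\psi=i\epsilon_R\xi\psi-\sigma^2\psi\,(h*|\psi|^2)+i\sigma^2g(-i\partial_t-\beta)\psi ,\qquad \psi(t,0)=\sech t .
\label{model}
\end{equation}
We assume that $h$ is real, with $h\in L^1$ and $h,h'\in L^\infty$. We assume that $g(\omega)=\int k(t)e^{-i\omega t}dt$ is real and odd, with $(1+|t|)k\in L^1$. Equation (\ref{cp}) corresponds formally to $\sigma^2h*=\epsilon_R\partial_t$ and $\sigma^2g(\omega)=-c_1\omega$. The choice $h=g=0$ is allowed, and gives exactly the cross talk part of Eq.~(\ref{cp}).

With strong radiation present, the soliton parameters are defined through the Zakharov--Shabat problem \cite{ZS}. For a field $q$ and $\lambda=\mu+i\kappa$ with $\kappa>0$, let
\begin{equation}
\varphi_1'=q\varphi_2,\qquad \varphi_2'=2i\lambda\varphi_2-\bar q\varphi_1,\qquad \varphi(-\infty)=(1,0),\qquad a(\lambda;q)=\varphi_1(+\infty).
\label{zs}
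\end{equation}
Let $\chi$ be the right Jost solution: $e^{2i\lambda t}\chi$ solves the same system, and $\chi(+\infty)=(0,1)$. Then $a=\det(\varphi,\chi)$. A zero $\lambda_1$ of $a$ defines an amplitude, a frequency and a position by
\begin{equation}
\lambda_1=\frac{-\beta+i\eta}{2},\qquad y=t+\frac1\eta\ln\frac{|\varphi(t;\lambda_1)|}{|\chi(t;\lambda_1)|},
\label{par}
\end{equation}
where $y$ does not depend on $t$. For a soliton $s=\eta\sech[\eta(t-y)]e^{i\beta t+i\alpha}$ these are the usual parameters, and $a=(\lambda-\lambda_1)/(\lambda-\bar\lambda_1)$. The unperturbed NLS flow conserves $a$ and gives $dy/dz=2\beta$.

We follow the zero that starts at $i/2$. A simple zero is a smooth function of $q\in L^2$. Hence $e^{-B}\psi$ obeys, for each path $B$, a semilinear equation with a locally Lipschitz nonlinearity. It has a unique local solution, which lies in all Sobolev spaces. The solution continues as long as its $H^1$ norm is bounded and $\eta$ and $\partial_\lambda a(\lambda_1)$ stay away from zero.

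\subsection{Statistics of soliton parameters and BER}

With $\rho(t)=\eta^2\sech^2(\eta t)$, the adiabatic rate of frequency shift is
\begin{equation}
f(\eta)=\frac1{2\eta}\left[\int\rho\,(h'*\rho)\,dt+\pi\int\omega g(\omega)\sech^2\frac{\pi\omega}{2\eta}\,d\omega\right].
\label{f}
\end{equation}
The formal substitution above gives $\sigma^2f=-\frac8{15}\epsilon_R\eta^4-\frac23c_1\eta^2$, as in Ref.~\cite{CP2008}.

\medskip\noindent
\textbf{Theorem.} \emph{Fix $h$, $g$ and any $\tau_0>0$, and let $\sigma\to0$. With probability tending to one, the solution of Eq.~(\ref{model}) exists for $\tau\le\tau_0$. In probability, uniformly on $[0,\tau_0]$,}
\begin{equation}
\eta\to\eta_*=e^{2B(\tau)-\tau},\qquad
\beta\to\beta_*=\int_0^\tau f(\eta_*)\,d\tau',\qquad
\sigma^2y\to y_*=2\int_0^\tau\beta_*\,d\tau' .
\label{main}
\end{equation}
\emph{Moreover, for each $\varepsilon>0$ the measure of $\{\tau\le\tau_0:\inf_s\|\psi-s\|_\infty>\varepsilon\}$ tends to zero in probability. The infimum is over solitons with amplitude $\eta(\tau)$ and frequency $\beta(\tau)$.}
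\medskip

The adiabatic theory gives Eq.~(\ref{main}) without the term $-\tau$. The value of this term can be anticipated from the result of Satsuma and Yajima \cite{SY}: for small $\theta$, multiplying a soliton by $e^\theta$ leaves $\beta$ unchanged and replaces $\eta$ by
\begin{equation}
\eta\,(2e^\theta-1)=\eta\exp[2\theta-\theta^2+O(\theta^3)].
\label{sy}
\end{equation}
What must be proved is that this response persists after a finite fraction of the energy has been radiated. We first draw the consequences of the theorem.

\emph{Radiated energy.} If $g=0$, the energy $M=\int|\psi|^2dt$ equals $2e^{2B}$ exactly. The soliton carries the energy $2\eta$, so that
\begin{equation}
2\eta/M\to e^{-\tau}.
\end{equation}

\emph{Mutual PDF.} By the Cameron--Martin formula, the law of $\tilde B=B-\tau/2$ on $[0,\tau]$ has density $\exp[-\tilde B(\tau)/2-\tau/8]$ with respect to Wiener measure. The triple $(\eta_*,\beta_*,y_*)$ is the same functional of $\tilde B$ as the adiabatic triple is of $B$. Their distributions are therefore related by
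\begin{equation}
G(\eta,\beta,y)=\eta^{-1/4}e^{-\tau/8}\,G_{\rm ad}(\eta,\beta,y).
\label{pdf}
\end{equation}
Every adiabatic average is corrected by inserting this weight.

\emph{BER.} For a threshold $\eta_{th}<1$, the contribution of amplitude decay to the BER is defined as the probability that $\eta\le\eta_{th}$ \cite{P2009}. It converges to
\begin{equation}
\frac12\operatorname{erfc}\left[\frac{|\ln\eta_{th}|-\tau}{(8\tau)^{1/2}}\right].
\end{equation}
This exceeds the adiabatic value at every distance. The ratio of the two tends to $\eta_{th}^{-1/4}$, not to one, as $\tau\to0$. For $\eta_{th}=1/2$ the excess is $19\%$.

\emph{Moments.} The limit law has $\langle\eta_*^n\rangle=e^{(2n^2-n)\tau}$. The narrow-band cross and self frequency shifts are proportional to $J_p=\int_0^\tau\eta_*^p\,d\tau'$, with $p=2$ and $p=4$, respectively. Gaussian averaging gives
\begin{equation}
\langle J_p^n\rangle=n!\int_{\tau>\tau_1>\dots>\tau_n>0}\ \prod_{m=1}^n e^{[2p^2(2m-1)-p]\tau_m}\,d\tau_m .
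\end{equation}
Radiation thus lowers the growth rate of the $n$th moment from $2p^2n^2$ to $2p^2n^2-pn$. The normalized moments keep the rate $2p^2n(n-1)$, so intermittency survives.

Typical realizations change qualitatively. The adiabatic $J_p$ diverges almost surely as $\tau\to\infty$, whereas ours converges. Dufresne's identity \cite{Duf} states that $\int_0^\infty e^{uB-v\tau}d\tau$ is distributed as $2/(u^2Z)$, where $Z$ is a gamma variable of shape $2v/u^2$. Hence the probability that $J_p(\infty)>x$ decays as $x^{-1/(2p)}$.

\section{Proof of the theorem}

We write $\|\cdot\|$ for the $L^2$ norm and $M(q)=\|q\|^2$. The largest energy in a window of length $L\ge1$ is
\[
m_L(q)=\sup_t\int_t^{t+L}|q|^2dt' .
\]

\subsection{Estimates for the scattering problem}

It is useful to replace $\bar q$ in Eq.~(\ref{zs}) by an independent function $p$. Define
\[
\cG p(t)=\int_{-\infty}^te^{2i\lambda(t-t')}p(t')\,dt',\qquad \ell=-\int q\,\cG p\,dt,\qquad \hat a=ae^{-\ell}.
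\]
The operator $\cG$ has norm $1/(2\kappa)$ on $L^2$. Its norm from $L^1$ to $L^2$, and from $L^2$ to $L^\infty$, is $(4\kappa)^{-1/2}$.

Let $\|q\|_*$ be the infimum of $\|q_1\|_1+\kappa^{-1/2}\|q_2\|$ over all splittings $q=q_1+q_2$. The $n$th term of the Volterra series for $a$ is an integral over $n$ ordered pairs of points, and is at most $(\|q\|_*\|p\|_*)^n/n!$. Therefore
\begin{equation}
|a-1|\le\exp(\|q\|_*\|p\|_*)-1 .
\label{vol}
\end{equation}
Thus $a$ is holomorphic in $(q,p)$ and, by Cauchy's estimate, Lipschitz on $\|\cdot\|_*$-bounded sets, uniformly in $\lambda$. The same holds for $\varphi(t)$ and $\chi(t)$.

\medskip\noindent
\textbf{Lemma 1.} \emph{Let $\|q\|^2,\|p\|^2\le m$ and $\|\cG\bar q\|^2,\|\cG p\|^2\le\nu$. If $m\nu(m/\kappa)^2\le2^{-10}$, then $|\ln\hat a|\le8m\nu$. If $m\le A\kappa$, then $|\hat a-1|\le C_A\,m\nu$.}

\emph{Proof.} The ratio $\Gamma=\varphi_2/\varphi_1$ satisfies $\Gamma=-\cG p-\cG(q\Gamma^2)$. Since $(|\cG p|^2)'\le2|p||\cG p|$, we have $\|\cG p\|_\infty^2\le2\sqrt{m\nu}$. Also $\|\cG(q\Gamma^2)\|_\infty\le\frac12\sqrt{m/\kappa}\,\|\Gamma\|_\infty^2$. Under the first hypothesis, continuity in $t$ gives $\|\Gamma\|_\infty\le2\|\cG p\|_\infty$. Now
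\[
\ln a=\int q\Gamma\,dt=\ell-\int(\cG^Tq)\,q\Gamma^2dt,\qquad \|\cG^Tq\|=\|\cG\bar q\|,
\]
which proves the first claim. The second follows from the first when $m\nu$ is small, and from Eq.~(\ref{vol}) otherwise. $\square$
\medskip

Since $2i\lambda\,\cG p=\cG p'-p$, Lemma 1 implies
\begin{equation}
|a|\ge\tfrac12\quad\text{if}\quad \|q\|_{H^1}\le K\ \text{ and }\ |\lambda|\ge C_K\max(1,\kappa^{-2}).
\label{far}
\end{equation}

We return to $p=\bar q$ and put
\[
n=\frac{|\varphi_2|^2}{|\varphi|^2},\qquad w=\frac{\varphi_2\bar\varphi_1}{|\varphi|^2},\qquad
\Lambda(q)=-\ln|a|,\qquad Q(q)=-\re\ell=2\kappa\|\cG\bar q\|^2 .
\]
Then $|w|^2=n(1-n)$, and Eq.~(\ref{zs}) gives
\begin{equation}
(\ln|\varphi|^2)'=-4\kappa n,\qquad
n'=-4\kappa|w|^2-2\re(qw),\qquad
w'=2i\lambda w+4\kappa nw-\bar q(1-2n).
\label{nw}
\end{equation}
In particular $|a|\le|\varphi|\le1$, and similarly $|\chi|\le1$. If $a\ne0$, then $\Lambda=2\kappa\cN$, where $\cN=\int n\,dt$. The last of Eqs.~(\ref{nw}) reads $\cG\bar q=-w+4\kappa\,\cG(nw)+2\cG(n\bar q)$. Taking norms, we find
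\begin{equation}
Q(q)\le\left(3+\sqrt{M/\kappa}\right)^2\Lambda(q).
\label{coer}
\end{equation}

Suppose that $a$ has no zeros in $\im\lambda\ge\delta$. Then $\Lambda$ is nonnegative and harmonic there. By Lemma 1, $\Lambda\sim M/(2\kappa)$ as $\kappa\to\infty$ on the imaginary axis. The Poisson representation therefore gives the sum rule
\begin{equation}
\int\Lambda\big|_{\lambda=\mu+i\delta}\,d\mu=\frac\pi2M .
\label{sum}
\end{equation}

If $q$ solves the unperturbed NLS equation, the second Lax equation is
\[
\varphi_z=\begin{pmatrix}i|q|^2&2\lambda q+iq_t\\-2\lambda\bar q+i\bar q_t&4i\lambda^2-i|q|^2\end{pmatrix}\varphi .
\]
It gives $(\ln|\varphi|^2)_z=-16\mu\kappa n-8\kappa\im(qw)$. Comparison with Eq.~(\ref{nw}) yields a conservation law with a nonnegative density,
\begin{equation}
n_z+\partial_tj=0,\qquad j=-4\mu n-2\im(qw).
\label{law}
\end{equation}
It extends from smooth solutions to $H^1$ solutions by continuity.

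Finally, let $\lambda_1$ be a zero of $a$, and evaluate $n$, $w$ and $\Gamma$ at $\lambda_1$. The Darboux transform of $q$ is $\tilde q=q+2\eta\bar w$. We use two classical facts (see Ref.~\cite{KT}): $\tilde q$ solves the NLS equation when $q$ does, and
\begin{equation}
a(\lambda;\tilde q)=a(\lambda;q)\,\frac{\lambda-\bar\lambda_1}{\lambda-\lambda_1}.
\label{darb}
\end{equation}
By Eq.~(\ref{nw}), $|\tilde q|^2=|q|^2-2\eta n'$. Since $n$ runs from $0$ to $1$, we get $M(\tilde q)=M(q)-2\eta$. It follows that $\eta\|w\|\le\|q\|$. The equation for $w'$ then bounds $\|\tilde q\|_{H^1}$ in terms of $\|q\|_{H^1}$ and $|\lambda_1|$.

\medskip\noindent
\textbf{Lemma 2.} \emph{Let $\eta\ge\eta_->0$, and let $m_L(\tilde q)$ be small enough in terms of $\eta_-$. Then there is a soliton $s$ with eigenvalue $\lambda_1$ such that $m_L(q-s)\le441\,m_L(\tilde q)$.}

\emph{Proof.} In terms of $\tilde q$, the Riccati equation becomes $\Gamma'=2i\bar\lambda_1\Gamma-\bar{\tilde q}-\tilde q\Gamma^2$. Choose $t_0$ with $|\Gamma(t_0)|=1$, and put $\Gamma_0=\Gamma(t_0)e^{2i\bar\lambda_1(t-t_0)}$. Integrating backward from $t_0$ gives
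\[
|\Gamma-\Gamma_0|\le5\,e^{-\eta|\cdot|}*|\tilde q|
\]
as long as $|\Gamma|\le2$. The right side is less than one, so the bound holds for all $t\le t_0$. Forward integration gives the same bound for $1/\Gamma-1/\Gamma_0$ on $t\ge t_0$.

The function $w=\Gamma/(1+|\Gamma|^2)$ is 1-Lipschitz both in $\Gamma$ and in $1/\Gamma$. Also, $s=-2\eta\bar\Gamma_0/(1+|\Gamma_0|^2)$ is a soliton with eigenvalue $\lambda_1$. Hence $|q-s|\le|\tilde q|+10\eta\,e^{-\eta|\cdot|}*|\tilde q|$. Minkowski's inequality completes the proof. $\square$

\subsection{Splitting of the field into separated pulses}

We use the profile decomposition \cite{HK}. Any bounded sequence in $H^1$ has a subsequence such that, for every $J$,
\[
q_n=\sum_{j=0}^Ju_j(\cdot-t_n^j)+r_n^J,\qquad \lim_{J\to\infty}\limsup_{n\to\infty}\|r_n^J\|_4=0 .
\]
Here $|t_n^i-t_n^j|\to\infty$ for $i\ne j$, the profile $u_j$ is the weak limit of $q_n(\cdot+t_n^j)$, and $\sum_jM(u_j)\le\liminf M(q_n)$. Every nonzero weak limit of translates of $q_n$ is a translate of a profile.

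Consider a perturbation
\begin{equation}
\Phi(q)=k*q+iq\,(h*|q|^2),
\label{Phi}
\end{equation}
where $k$ may now be any finite measure. The noise corresponds to $\Phi(q)=q$. The frequency shift terms correspond to Eq.~(\ref{Phi}) with $k(t)e^{i\beta t}$ in place of $k$. For complex $\theta$, let $q^\theta$ denote the pair $(q+\theta\Phi(q),\ \bar q+\theta\overline{\Phi(q)})$. Along a further subsequence,
\begin{equation}
\hat a(\lambda;q_n^\theta)\to\prod_j\hat a(\lambda;u_j^\theta),\qquad
Q(q_n^\theta)\to\sum_jQ(u_j^\theta)+Q_\infty(\theta).
\label{fact}
\end{equation}
The first limit is locally uniform in $(\lambda,\theta)$. The second is for fixed $\lambda$ and real $\theta$, with $Q_\infty(\theta)=\lim_J\lim_nQ(r_n^J+\theta k*r_n^J)\ge0$.

To prove Eq.~(\ref{fact}), recall that $\hat a$ is the regularized determinant $\det_2(1-\mathcal K)$ of $\mathcal K=(-\partial_t-i\lambda)^{-1}q\,(\partial_t-i\lambda)^{-1}p$ \cite{KVZ}. The Kato--Seiler--Simon inequality bounds the Hilbert--Schmidt norm of $\mathcal K$ by $C_\lambda\|q\|_4\|p\|_4$, and $\det_2$ is Lipschitz on bounded sets in that norm \cite{Simon}. Thus $\hat a$ is Lipschitz on bounded subsets of $L^4$. The cubic term in $\Phi$ is Lipschitz from such subsets to $L^2\cap L^4$.

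We may therefore drop $r_n^J$ from $\hat a$ and from the cubic term, and approximate the finitely many $u_j^\theta$ by compactly supported pairs. Between distant supports $\varphi_2$ decays to zero, so in the limit $a$ is multiplicative and $\ell$ is additive. This gives the first limit. The form $Q$ is bounded and translation invariant, so its cross terms vanish by weak convergence. This gives the second. The argument also applies when $k$ varies along a sequence that converges in $L^1$.

Since $\Lambda=Q-\ln|\hat a|$, we obtain
\begin{equation}
\Lambda(q_n^\theta)\to\sum_j\Lambda(u_j^\theta)+Q_\infty(\theta)
\label{add}
\end{equation}
near $\theta=0$, together with the $\theta$-derivatives, whenever $\Lambda(q_n)$ is bounded. In particular, an upper bound on $\Lambda$ passes to weak limits.

\subsection{Spreading of solutions without large solitons}

\noindent
\textbf{Proposition 1.} \emph{Given $K,R,\delta,L,\varepsilon>0$, there is a distance $Z$ with the following property. Let $q$ solve the unperturbed NLS equation, with $\|q(0)\|_{H^1}\le K$ and $|a(\lambda;q)|\ge e^{-R}$ for $\im\lambda\ge\delta$. Then $m_L(q(z))\le4R\delta$ for all $z\in[0,Z]$ outside a set of measure at most $\varepsilon Z$.}
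\medskip

The essential feature is that the bound $4R\delta$ does not depend on the total energy.

\emph{Proof.} Suppose that there are counterexamples $q_n$ with $Z_n\to\infty$. Let $\mathcal X$ be the weak $H^1$ closure of the set of all $q_n(\cdot+t,z)$. By the conservation laws, $\mathcal X$ is compact and metrizable. Translations and the NLS flow $U_z$ act on it by homeomorphisms that fix $0$. (Weak continuity of $U_z$ follows from local compactness and uniqueness of $H^1$ solutions.) By Eq.~(\ref{add}), every $u\in\mathcal X$ has $\Lambda\le R$ for $\im\lambda\ge\delta$.

\emph{An invariant measure.} On $\mathcal X\setminus\{0\}$ define measures $\pi_n$ by
\[
\int H\,d\pi_n=\frac1{Z_n}\int_0^{Z_n}dz\int dt\,H\big(q_n(\cdot+t,z)\big).
\]
Each compact set lies in $\{\int_{-r}^r|u|^2>1/r\}$ for some $r$, and so has measure at most $2r^2K^2$. A subsequence therefore converges vaguely to a Radon measure $\pi_\infty$. This measure is invariant under translations and, since $Z_n\to\infty$, under $U_z$. Also $\int|u(0)|^2d\pi_\infty\le K^2$.

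The set $\mathcal F=\{u\in\mathcal X:\int_0^{L+1}|u|^2\ge4R\delta\}$ is compact. The counterexamples give $\pi_n(\mathcal F)\ge\varepsilon$, hence $\pi_\infty(\mathcal F)\ge\varepsilon$.

Let $H,p_1,p_2$ be nonnegative functionals, with $H$ translation invariant. Fubini's theorem and translation invariance give
\begin{equation}
\int Hp_1[p_2]\,d\pi_\infty=\int Hp_2[p_1]\,d\pi_\infty,\qquad [p](u)=\int p\big(u(\cdot+t)\big)dt .
\label{swap}
\end{equation}
Write $\langle\!\langle H\rangle\!\rangle=\int H|u(0)|^2d\pi_\infty$. Take $p_1=|u(0)|^2$ and $p_2=|(U_zu)(0)|^2$, so that $[p_1]=[p_2]=M$. Applying Eq.~(\ref{swap}) to $(H\circ U_z)/M$ shows that $\langle\!\langle H\circ U_z\rangle\!\rangle=\langle\!\langle H\rangle\!\rangle$.

\emph{Equality of velocities.} Fix $\lambda=\mu+i\delta$. Let $j_0=2\im(\bar uu_t)$ be the energy flux, and let $v=M^{-1}\int j_0\,dt$. Both $v$ and $\cN\le R/(2\delta)$ are conserved. The functional
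\[
I_r=\iint r\tanh\frac{t-t'}{r}\,n(t)\,|u(t')|^2\,dt\,dt'
\]
is bounded and translation invariant. By Eq.~(\ref{law}),
\[
\frac{dI_r}{dz}=\iint\sech^2\frac{t-t'}{r}\,\big[j(t)|u(t')|^2-n(t)j_0(t')\big]\,dt\,dt' ,
\]
which is bounded uniformly in $r$ and $u$. If a set $E$ is invariant under translations and under the flow, then $\langle\!\langle1_E\,dI_r/dz\rangle\!\rangle=0$. Letting $r\to\infty$, we obtain
\[
\Big\langle\!\Big\langle1_E\,M\Big[(4\mu+v)\cN+2\int\im(uw)\,dt\Big]\Big\rangle\!\Big\rangle=0 .
\]
Now $|\int\im(uw)\,dt|\le\sqrt{M\cN}$. On each of the invariant sets $\{\pm(4\mu+v)\cN>2\sqrt{M\cN}\}$ the square bracket has a strict sign. Both sets therefore have $\langle\!\langle1_E\rangle\!\rangle=0$. Using rational $\mu$ and then continuity, we conclude that almost every $u$ satisfies
\[
\Lambda\big|_{\lambda=\mu+i\delta}\le\min\left[R,\ \frac{\delta M}{2(\mu+v/4)^2}\right]\quad\text{for all }\mu .
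\]
The sum rule (\ref{sum}) gives $\pi M/2\le2\sqrt{2R\delta M}$, that is, $M\le32R\delta/\pi^2<4R\delta$.

Hence $H=1_{\{M\ge4R\delta\}}$ has $\langle\!\langle H\rangle\!\rangle=0$. Equation (\ref{swap}) with $p_1=|u(0)|^2$ and $p_2=1_{\mathcal F}$ now gives $\pi_\infty(\mathcal F)=0$, which is a contradiction. $\square$

\subsection{Response of the scattering data}

For a field $q$ with a distinguished zero $\lambda_1$, define
\[
X(\lambda;q)=-\ln|a(\lambda;\tilde q)|\ge0 .
\]
Fix $K$, $\eta_-\le1$ and $R$. For $\delta\le\eta_-/4$, let $\cA(\delta)$ be the set of fields with
\[
\|q\|_{H^1}\le K,\qquad \eta\ge\eta_-,\qquad X(\lambda;q)\le R\ \text{ for }\im\lambda\ge\delta .
\]
On this set $\lambda_1$ is bounded by Eq.~(\ref{far}), and $|\partial_\lambda a(\lambda_1)|\ge e^{-R}/\eta$ by Eq.~(\ref{darb}).

Cauchy's estimate applied to $a=\det(\varphi,\chi)$ gives $|\partial_\lambda a(\lambda_1)|\le2(|\varphi|+|\chi|)/\eta$. Hence $|\varphi|=|\chi|\ge e^{-R}/4$ at $t=y$. It follows that $\lambda_1$, $y$, and $X(\lambda)$ for $\delta\le\im\lambda\le\eta_-/4$ are smooth on an $L^2$ ball of fixed radius around each point of $\cA(\delta)$. Their derivatives are bounded by constants that depend on $\delta$. We call these the rough bounds.

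For a functional $I$, put
\[
\cD^mI=\partial_\theta^mI(e^\theta q)\big|_{\theta=0},\qquad \cP I=\partial_\theta I\big(q+\theta\Phi(q)\big)\big|_{\theta=0},
\]
where $\Phi$ represents the frequency shift terms. We call $q\in\cA(\delta)$ \emph{$L$-spread} if $m_L(q-s)\le2000R\delta$ for some soliton $s$ with the eigenvalue $\lambda_1$ of $q$.

\medskip\noindent
\textbf{Proposition 2.} \emph{There are constants $C$ and $\kappa_*$ depending on $K,\eta_-,R,h,k$, and a constant $C_0$ depending only on $K,\eta_-$, with the following property. Let $\delta\le\kappa=\im\lambda\le\kappa_*$ and $\gamma=\sqrt{\delta/\kappa}$. If $L=L(\delta,\lambda)$ is large enough, every $L$-spread $q\in\cA(\delta)$ satisfies}
\begin{gather}
|\cD\lambda_1-i\eta|+|\cD^2\lambda_1-i\eta|+|\cP\lambda_1+f(\eta)/2|\le C\sqrt\delta,
\label{r1}\\
|\cD X-2X|\le C\gamma,\qquad |\cD^2X-4X|\le2C_0+C\gamma,\qquad |\cP X|\le2\|k\|_1X+C\gamma .
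\label{r2}
\end{gather}

\emph{Proof.} After doubling $C$, it suffices to prove the bounds in the limit along a subsequence of any sequence of $L_n$-spread fields $q_n$ with $L_n\to\infty$. Translate so that the solitons converge to a soliton $s$, and apply the profile decomposition with $t_n^0=0$. Since $L_n\to\infty$,
\[
\|u_0-s\|^2\le2000R\delta,\qquad M(u_j)\le2000R\delta\quad(j\ge1).
\]
We also have $\|\Phi(u_0)-\Phi(s)\|\le C\sqrt\delta$, and $s$ and $\Phi(s)$ are bounded in $L^1$.

\emph{The eigenvalue.} For small $\kappa_*$, Eq.~(\ref{vol}) shows that the factors with $j\ge1$ in Eq.~(\ref{fact}) do not vanish near $\lambda_1$. The zero $\lambda_1(q_n^\theta)$ therefore converges to $\lambda_1(u_0^\theta)$. Near $\lambda_1$ we have $a(\cdot\,;u_0^\theta)-a(\cdot\,;s^\theta)=O(\sqrt\delta)$. By Rouch\'e's theorem, $\lambda_1(u_0^\theta)-\lambda_1(s^\theta)=O(\sqrt\delta)$ on a fixed disk in $\theta$. Cauchy's estimate gives the same bound for the derivatives.

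For the soliton itself, Eq.~(\ref{sy}) gives $\cD\lambda_1=\cD^2\lambda_1=i\eta$. To first order, $2\eta$ and $2\eta\beta$ change at the same rates as the energy and the momentum $\int\im(\bar ss_t)\,dt$ \cite{Kaup}. Since $g$ is odd, this gives $\cP\eta=0$ and $\cP\beta=f(\eta)$. This proves Eq.~(\ref{r1}).

\emph{The main profile.} By Eqs.~(\ref{darb}) and (\ref{add}),
\[
X(q_n^\theta)\to X(u_0^\theta)+\sum_{j\ge1}\Lambda(u_j^\theta)+Q_\infty(\theta).
\]
All terms are nonnegative, so their sum at $\theta=0$ is at most $R$. In the rest of this proof, error terms bound a function and its first two $\theta$-derivatives at $\theta=0$.

The pair $s^\theta$ is bounded in $\|\cdot\|_*$ uniformly in $\kappa$, and $\|u_0^\theta-s^\theta\|_*\le C\gamma$. Since $\kappa\le\eta/4$, we have $|a(\lambda;s)|\ge1/3$ and $|a(\lambda;u_0)|\ge e^{-R}/3$. The Lipschitz bound following Eq.~(\ref{vol}) and the eigenvalue estimate give
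\[
X(u_0^\theta)=X(s^\theta)+O(\gamma).
\]
The function $X(s^\theta)$ is nonnegative and vanishes at $\theta=0$, so its first derivative vanishes there. For $\Phi(q)=q$, Eq.~(\ref{vol}) and Cauchy's estimate bound its second derivative by a constant $2C_0$, independent of $R$, $\delta$ and $\lambda$.

\emph{The other profiles.} Let $u=u_j$ with $j\ge1$, and put $V=h*|u|^2$. Then $\|V\|_\infty+\|V'\|_\infty\le C\delta$. The identity $\cG(V\bar u)=V\cG\bar u-\cG(V'\cG\bar u)$ gives $\|\cG(V\bar u)\|\le C\gamma^2\|\cG\bar u\|$. Convolutions commute with $\cG$, and $Q(u)\le C\Lambda(u)$ by Eq.~(\ref{coer}).

Lemma 1 therefore applies to $u^\theta$ for $|\theta|\le1$, with $m=C\delta$ and $\nu=C\Lambda(u)/\kappa$. Since $|\hat a(\lambda;u)|\ge e^{-R}$, we get
\[
\Lambda(u^\theta)=Q(u+\theta k*u)+O\big(\gamma^2\Lambda(u)\big).
\]
These errors sum to $O(\gamma^2R)$. Altogether,
\[
\lim X(q_n^\theta)=X(s^\theta)+\bar Q(\theta)+O(\gamma),\qquad \bar Q(\theta)=Q_\infty(\theta)+\sum_{j\ge1}Q(u_j+\theta k*u_j).
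\]
In particular, $\bar Q(0)=\lim X(q_n)+O(\gamma)$. For the noise, $\bar Q(\theta)=(1+\theta)^2\bar Q(0)$. For the frequency shift terms, $|\bar Q'(0)|\le2\|k\|_1\bar Q(0)$. This proves Eq.~(\ref{r2}). $\square$

\subsection{Exclusion of secondary solitons}

Let $I$ be a smooth functional conserved by the NLS flow. The field $e^{-B}\psi$ is adapted and differentiable in $\tau$, so the ordinary It\^o formula gives
\begin{equation}
dI=\cD I\,dB+\left(\tfrac12\cD^2I+\cP I\right)d\tau .
\label{ito}
\end{equation}

We apply this first to $\mathcal E=\|\psi_t\|^2-\|\psi\|_4^4+M^3$. The inequality $\|\psi\|_4^4\le M^{3/2}\|\psi_t\|$ gives $2\mathcal E\ge\|\psi_t\|^2+M^3$. The $h$ term contributes at most $2\|h'\|_\infty M^{3/2}\|\psi_t\|$ to $\cP\mathcal E$. With Young's inequality for the $k$ term, we get $|\cD^2\mathcal E|+|\cP\mathcal E|\le C\mathcal E$. Thus $e^{-C\tau}\mathcal E$ is a nonnegative local supermartingale. The probability that $\|\psi\|_{H^1}$ reaches $K$ by $\tau_0$ is therefore small for large $K$, uniformly in $\sigma$.

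Fix large $b$ and $K$, and put $\eta_-=e^{-2b-\tau_0-1}$. This determines $C_0$. Then put
\[
R=1+e^{2b+2\|k\|_1\tau_0}\left(1+C_0\tau_0e^{2b}\right).
\]
For $\kappa_j=2^{-j}\le\kappa_*$, let $T_j$ be the first $\tau$ at which one of the following holds:
\[
\tau=\tau_0,\qquad |B|=b,\qquad \|\psi\|_{H^1}=K,\qquad \eta=\eta_-,\qquad \sup_{\im\lambda\ge\kappa_j}X=R .
\]
Up to $T_j$ the solution exists and belongs to $\cA(\kappa_j)$. Let $\Omega_j$ be the event that the last condition holds at $T_j$. Then $T_{j+1}\le T_j$ and $\Omega_j\subset\Omega_{j+1}$.

\medskip\noindent
\textbf{Lemma 3.} \emph{For fixed large $j$ and fixed $L$, the measure of the set of $\tau<T_j$ at which $\psi\in\cA(\kappa_j)$ is not $L$-spread tends to zero almost surely as $\sigma\to0$.}

\emph{Proof.} Given $\varepsilon$, take $Z$ from Proposition 1 for the Darboux transforms of the fields in $\cA(\kappa_j)$. Divide the fiber into segments of length $Z$. On each segment, let $q$ be the unperturbed solution that agrees with $\psi$ at its start. Proposition 1 applied to $\tilde q$, followed by Lemma 2, gives $m_L(q-s)\le1764R\kappa_j$ outside a fraction $\varepsilon$ of the segment.

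The fields are bounded in $L^\infty$, so Gronwall's inequality gives $\|\psi-q\|\le C_Z(\operatorname{osc}B+\sigma^2)$ before $T_j$. Here the oscillation is taken over a $\tau$-interval of length $\sigma^2Z$. This bound tends to zero uniformly over the segments. By the rough bounds, so does the difference between the two eigenvalues. After an $o(1)$ change of $s$, the field $\psi$ is $L$-spread outside the same exceptional set. Since $\varepsilon$ is arbitrary, the lemma follows. $\square$

\medskip\noindent
\textbf{Proposition 3.} \emph{For each large $j$, the probability of $\Omega_j$ tends to zero as $\sigma\to0$.}
\medskip

A single scale cannot give this result, because the errors in Eq.~(\ref{r2}) are not small when $\kappa=\delta$. We show instead that losing control of scale $j$ takes a distance of order $1/j$. These distances have an infinite sum, as in Osgood's uniqueness criterion.

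\emph{Proof.} Fix large $j_0<J$. For $\tau<T_{j_0}$, let $i(\tau)$ be the largest $i\le J$ with $\tau<T_i$. For $j_0\le j\le J$ define
\[
V_j=\int_0^{T_j}2^{-[i(\tau)-j]/2}\,d\tau .
\]
Summing a geometric series at each $\tau$ gives
\begin{equation}
\sum_{j=j_0}^JV_j\le4\tau_0 .
\label{budget}
\end{equation}

Take $\im\lambda=\kappa_j$, and put $W=e^{-2B-2\|k\|_1\tau}$. By Eq.~(\ref{ito}),
\[
d(WX)=W(\cD X-2X)\,dB+W\left[\tfrac12(\cD^2X-4X)-2(\cD X-2X)+\cP X-2\|k\|_1X\right]d\tau .
\]
We apply Eq.~(\ref{r2}) with $\delta=\kappa_{i(\tau)}$, so that $\gamma=2^{-[i(\tau)-j]/2}\le1$. On the exceptional sets of Lemma 3 we use the rough bounds. Since $X=0$ initially, for $\tau\le T_j$ we have
\begin{equation}
WX\le C_0\tau_0e^{2b}+\mathcal M+CV_j+o(1),\qquad [\mathcal M]\le CV_j+o(1).
\label{WX}
\end{equation}
Here $\mathcal M$ is the martingale term and $[\mathcal M]$ is its quadratic variation. The constant $C$ does not depend on $j$, $J$ or $\lambda$. The terms $o(1)$ vanish almost surely as $\sigma\to0$ at fixed $J$ and $\lambda$.

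On $\Omega_j$, the maximum principle and Eq.~(\ref{far}) show that $X=R$ at $\tau=T_j$ for some $\lambda$ with $\im\lambda=\kappa_j$ and $|\lambda|\le C\kappa_j^{-2}$. Cover this segment by a grid of spacing $\kappa_je^{-R}$, which has at most $C8^j$ points. Since $|a|\le1$, we have $|\partial_\lambda a(\lambda;\tilde\psi)|\le1/\kappa_j$. Hence $X\ge R-\ln2$ at some grid point. By the choice of $R$, at this point
\begin{equation}
WX\ge1+C_0\tau_0e^{2b}.
\label{hit}
\end{equation}

The process $\exp(6j\mathcal M-18j^2[\mathcal M])$ is a nonnegative supermartingale. Therefore $\mathcal M\le\frac12+3j[\mathcal M]$ throughout, except with probability $e^{-3j}$. This bound holds at all grid points of all levels $j_0\le j\le J$, except with probability
\[
\sum_{j\ge j_0}C\,8^je^{-3j}\le C2^{-j_0}.
\]

Suppose that it does hold and that $\Omega_{j_0}$ occurs. Then every $\Omega_j$ with $j\ge j_0$ occurs. Equations (\ref{WX}) and (\ref{hit}) give $V_j\ge c/j-o(1)$, with $c>0$ independent of $j$ and $J$. Choose $J$ so that $c\sum_{j=j_0}^J1/j>4\tau_0+1$. By Eq.~(\ref{budget}), the finitely many $o(1)$ terms must then sum to more than one, which has vanishing probability.

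Thus $\limsup_{\sigma\to0}\operatorname{Prob}(\Omega_{j_0})\le C2^{-j_0}$. The events $\Omega_j$ increase with $j$, so letting $j_0\to\infty$ proves the claim. $\square$

\subsection{Dynamics of the soliton parameters}

We apply Eq.~(\ref{ito}) to $\ln\eta$ and $\beta$ on $[0,T_j]$. When $\psi$ is $L$-spread, Eq.~(\ref{r1}) gives, up to errors $O(\sqrt{\kappa_j})$,
\[
\cD\ln\eta=2,\qquad \cD^2\ln\eta=\frac{\cD^2\eta}{\eta}-\frac{(\cD\eta)^2}{\eta^2}=-2,\qquad \cP\ln\eta=0,
\]
\[
\cD\beta=\cD^2\beta=0,\qquad \cP\beta=f(\eta).
\]
The remaining values of $\tau$ contribute nothing in the limit, by Lemma 3 and the rough bounds. Doob's inequality then yields
\begin{equation}
\limsup_{\sigma\to0}\Big\langle\sup_{\tau\le T_j}\Big[\,|\ln\eta-2B+\tau|^2+\Big|\beta-\int_0^\tau f(\eta)\,d\tau'\Big|^2\Big]\Big\rangle\le C\kappa_j ,
\label{doob}
\end{equation}
with $C$ independent of $j$. The position obeys Eq.~(\ref{ito}) with the additional term $2\sigma^{-2}\beta\,d\tau$. The rough bounds therefore give $\sigma^2y-2\int_0^\tau\beta\,d\tau'\to0$ in probability, uniformly on $[0,T_j]$.

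It remains to remove the stopping. If $|B|\le b$ and $|\ln\eta-2B+\tau|<1$, then $\eta>\eta_-$. Proposition 3 excludes $\Omega_j$. The stops at $|B|=b$ and $\|\psi\|_{H^1}=K$ have small probability for large $b$ and $K$. We let $\sigma\to0$, then $j\to\infty$, and finally $b,K\to\infty$. Since $f$ is continuous, this proves existence up to $\tau_0$ and Eq.~(\ref{main}).

The last statement of the theorem follows from Lemma 3 and the inequality $\|v\|_\infty^2\le m_1(v)+2\sqrt{m_1(v)}\,\|v_t\|$, applied to $v=\psi-s$. $\square$

\section{Conclusions}

We determined the weak-noise statistics of a soliton under Raman cross talk, with no assumption on the emitted radiation and over distances on which it may carry most of the energy. The amplitude remains lognormal and the frequency shifts remain intermittent. However, the adiabatic theory misses the decay factor $e^{-\tau}$, and it underestimates the BER due to amplitude decay. The correction to the mutual PDF is the weight $\eta^{-1/4}e^{-\tau/8}$.

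At $\tau\simeq0.006$, this weight differs from one by less than $10\%$ for $0.7\le\eta\le1.4$. This is consistent with the agreement reported in Ref.~\cite{CP2008}. The comparison is only indicative, because the theorem assumes smooth frequency shift terms of order $\sigma^2$. The simulated system used the derivative terms of Eq.~(\ref{cp}), with $\epsilon_R\simeq1.3\sigma^2$ but $c_1\simeq100\sigma^2$.

Two further questions remain open. Our proof uses compactness and gives no rate of convergence in $\sigma$. It also determines the position only on its natural scale $\sigma^{-2}$, so it does not give the timing errors for a detector window of fixed width.

\end{document}
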